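\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=2.45cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lm}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\E}{\mathcal{E}}

\title{Topological equisingularity over a base of arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study topological equisingularity for arbitrary families of complex analytic germs. The fibers may have any dimension and any singularities, the base may be singular, and flatness is not assumed. We prove that a family is topologically equisingular at all its points if and only if the same holds for its pullback to every holomorphic disk. We then show that the equisingular points of a holomorphic map form a Zariski open set. We also compare abstract and ambient equisingularity. They are equivalent in codimension at least two and for isolated hypersurface singularities, and an example shows that they differ for hypersurfaces with nonisolated singularities. As an application, we prove Greuel's conjecture on the embedded topological triviality of families of curves, and we obtain a numerical criterion for the ambient equisingularity of reduced curves over any base.
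\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $h\colon X\to Y$ be a holomorphic map, viewed as the family of its fibers. Our questions are local on $X$, so after passing to the graph of $h$ we may work in the following setting.

\textbf{Family setup.} Let $Y$ be a reduced complex space, $\Omega$ an open subset of $\C^n$, and $X$ a closed analytic subspace of $\Omega\times Y$. The map $h$ is the projection, and the fibers $X_y$ are regarded as subspaces of $\Omega$. We allow finitely many closed analytic subsets $X^1,\dots,X^s$ of $X$ to be {\it marked}. A topological embedding $e$ of a subset $A$ of $X_y$ into $X_{y'}$ is {\it admissible} if $e^{-1}(X^i_{y'})=A\cap X^i_y$ for all $i$. A holomorphic map $Y'\to Y$ pulls back $X$ and the $X^i$ to a family over $Y'$.

\begin{definition}
The family is {\it topologically equisingular}, or simply {\it equisingular}, at $(z,y)\in X$ if there are open neighborhoods $U$ of $z$ in $X_y$ and $N$ of $y$ in $Y$, and a homeomorphism $\phi$ over $N$ from $U\times N$ onto an open subset of $X$, such that every $\phi_{y'}\colon U\to X_{y'}$ is admissible and $\phi_y$ is the inclusion. It is {\it ambiently equisingular} at $(z,y)$ if the family $\Omega\times Y\to Y$, with $X$ and the $X^i$ marked, is equisingular there. Denote by $\Sigma(h)$ the closed set of points of $X$ at which the family is not equisingular.
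\end{definition}

Many criteria for equisingularity were first proved for one-parameter families. This is the case for the theorem of Buchweitz and Greuel on reduced curves \cite{BG80}, for its versions for generically reduced curves \cite{BSS,Gre17}, and for the recent solution of the $\mu$-constant problem for surfaces \cite{OAI26}. Larger bases have been treated one class of singularities at a time (see \cite{Kin80,Le15}). Recently Bengu\c{s}-Lasnier, Gaffney and Rangachev \cite[Thm.\ 1.3]{BGR} extended the Buchweitz--Greuel criterion to smooth bases of any dimension, using the Milnor number and simultaneous normalization. Our first result says that the passage from one parameter to many is always possible. Denote by $\D$ the open unit disk.

\begin{theorem}\label{disk}
The following are equivalent.
\begin{enumerate}
\item[(i)] The family $h$ is equisingular at every point of $X$.
\item[(ii)] For every holomorphic map $\gamma\colon\D\to Y$, the pullback of $h$ by $\gamma$ is equisingular at every point of its fiber over $0$.
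\end{enumerate}
\end{theorem}

Because marked subsets are allowed, the theorem applies to ambient equisingularity and to equisingularity along a section. No uniformity in $\gamma$ is required in (ii). Generic disks do not suffice (Ex.\ \ref{generic}).

When $\dim Y=1$, the map $h$ has a stratification satisfying Thom's condition \cite{Hir77}, and it follows that $\Sigma(h)$ is a union of strata. When $\dim Y>1$, such a stratification need not exist, and the germs of $h$ may have infinitely many topological types. Generic triviality theorems (see \cite{Var72}, the survey \cite{Par20}, and \cite{PR26}) then give at best an analytic set that contains the points where triviality fails. Our second result concerns the set $\Sigma(h)$ itself. It takes the place of the Zariski semicontinuity of the Milnor number \cite[Sct.\ 6]{BGR} in situations where no numerical invariant is available.

\begin{theorem}\label{open}
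For every holomorphic map $h\colon X\to Y$, the set $\Sigma(h)$ is a closed complex analytic subset of $X$. If $h$ and the marked subsets are algebraic, then $\Sigma(h)$ is algebraic.
\end{theorem}

\textbf{Ambient equisingularity.} Greuel \cite[Sct.\ 10, Conj.\ 1]{Gre17} conjectured that topological triviality of a family of curves can be realized by a homeomorphism of the ambient space. The topological approach to Whitney equisingularity in the last remark of \cite[Sct.\ 7]{BGR} is conditional on this statement. We treat the question for fibers of all dimensions.

\begin{theorem}\label{ambient}
Let $(X,0)\subset(\C^n,0)\times(Y,0)$ be equisingular at $0$. Then it is ambiently equisingular at $0$ in each of the following cases.
\begin{enumerate}
\item[(i)] $\dim X_0\le n-2$.
\item[(ii)] $n\geq 2$, the fiber $X_0$ is smooth of dimension $n-1$ away from $0$, and no subsets are marked.
\end{enumerate}
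On the other hand, the family of reduced hypersurfaces in $\C^6$ with parameter $t$ given by
\begin{equation}\label{example}
ap^2+tpq+bq^2+u^3+v^5=0
\end{equation}
is equisingular at every point, but it is not ambiently equisingular at $0$.
\end{theorem}

Case (ii) with $n=3$ relies on the preprint \cite{OAI26}. No other statement in this paper depends on it. For curves we obtain the following result, whose first part is Greuel's conjecture. For a reduced curve $X_y$, denote by $\mu_y$ the sum of the Milnor numbers of its singular points.

\begin{corollary}\label{curves}
Let $(X,0)\subset(\C^n,0)\times(Y,0)$ be a flat family of generically reduced curves over an arbitrary reduced germ $(Y,0)$.
\begin{enumerate}
\item[(i)] If the family is equisingular at $0$, then it is ambiently equisingular at $0$.
\item[(ii)] Suppose $X_0$ is reduced. Then the family is ambiently equisingular at $0$ if and only if, for small representatives, $y\mapsto\mu_y$ is constant and each $X_y$ has at most one point with more than one branch.
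\end{enumerate}
\end{corollary}

The three theorems rest on Thm.\ \ref{criterion}: a family is equisingular as soon as nearby fibers are locally related by homeomorphisms that move points only slightly. This is a local version of the theorem of Dyer and Hamstrom on completely regular maps \cite{DH58}. We follow their method, combining Michael's selection theorem \cite{Mic56} with Siebenmann's deformation principle \cite{Sie72a}. To produce small homeomorphisms, we trivialize the family together with a fine cubical grid over pieces of the base. This compares an arbitrary nearby fiber with a fiber over a disk. For Thm.\ \ref{open} we also flatten the relative conormal spaces by blowing up the base, an idea due to Sabbah \cite{Sab83}. A reduction to one-parameter families for a different problem, the smoothness of normalized homotopy fiber bundles, appears in \cite[Prop.\ 12]{BK12}.

\section{Regular convergence of fibers}

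\subsection{Small embeddings}
Fix $y\in Y$ and an open set $W$ which is relatively compact in $\Omega$.

\begin{definition}
For $y'\in Y$, let $d_W(y')\in[0,\infty]$ be the infimum of the numbers $\epsilon>0$ for which there is an admissible open embedding $g\colon X_y\cap W\to X_{y'}$ with the following properties:
\begin{enumerate}
\item[(a)] $g$ moves each point by less than $\epsilon$;
\item[(b)] the image of $g$ contains each point of $X_{y'}\cap W$ at distance at least $\epsilon$ from $\partial W$.
\end{enumerate}
A sequence $y_j\to y$ is {\it regular on} $W$ if $d_W(y_j)\to0$. It is {\it regular at} $z\in\Omega$ if it is regular on some neighborhood of $z$.
\end{definition}

Thus regularity on $W$ means that for large $j$ there are admissible open embeddings $g_j\colon X_y\cap W\to X_{y_j}$ which tend uniformly to the inclusion, and whose images eventually contain $X_{y_j}\cap L$ for each compact $L\subset W$. We call the $g_j$ {\it comparison maps}. Regularity passes to open subsets of $W$. Because $X$ is closed, every sequence $y_j\to y$ is regular at the points outside $X_y$.

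\begin{lm}\label{compare}
Let $Q\subset\Omega$ be a compact set containing the $3\epsilon$-neighborhood of $W$. Suppose there is an admissible homeomorphism $k\colon X_{y'}\cap Q\to X_{y''}\cap Q$ that moves each point by less than $\epsilon$. If $d_W(y')<\epsilon$, then $d_W(y'')\le2\epsilon$.
\end{lm}
\begin{proof}
Let $g$ satisfy (a) and (b) for $y'$ and $\epsilon$. The image of $kg$ lies in the interior of $Q$, so $kg$ is an open embedding into $X_{y''}$. It satisfies (a) for $2\epsilon$. If $w\in X_{y''}\cap W$ is at distance at least $2\epsilon$ from $\partial W$, then $k^{-1}(w)$ lies in $W$ at distance at least $\epsilon$ from $\partial W$. Hence $k^{-1}(w)$ is in the image of $g$.
\end{proof}

\subsection{The deformation principle}
By \cite{Loj64} each fiber has a triangulation in which the marked subsets are subcomplexes. So the following form of the deformation principle of \cite{Sie72a}, in its version that respects subcomplexes, applies to the fibers. Spaces of maps carry the compact-open topology.

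\begin{theorem}[Siebenmann]\label{sieb}
Let $F$ be a locally compact polyhedron with finitely many marked closed subpolyhedra. Let $O\subset F$ be open and let $C\subset O$ be compact. Then there is a compact set $C'\subset O$ with the following property. To each admissible open embedding $f\colon O\to F$ close enough to the inclusion one can assign, continuously in $f$, an isotopy $(\theta^f_t)_{0\le t\le1}$ of admissible homeomorphisms of $F$ supported in $C'$, such that $\theta^f_0=\mathrm{id}$ and $\theta^f_1=f$ on $C$. If $f$ is the inclusion, then $\theta^f_t=\mathrm{id}$ for all $t$.
\end{theorem}

Siebenmann deforms $f$ through embeddings $f_t$ to one that is the inclusion on $C$. In that notation, $\theta^f_t$ is $f\circ f_t^{-1}$ extended by the identity.

\begin{lm}\label{glue}
If $y_j\to y$ is regular at each point of a compact set $L\subset\Omega$, then it is regular on a neighborhood of $L$.
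\end{lm}
\begin{proof}
By induction we may assume that $L=L_1\cup L_2$ with $L_1,L_2$ compact, and that there are comparison maps $g_j$ and $g'_j$ on open sets $W_1\supset L_1$ and $W_2\supset L_2$. Choose open sets $V_i$ and $O$ with
$$L_i\subset V_i\Subset W_i,\qquad \overline{V_1}\cap\overline{V_2}\subset O\Subset W_1\cap W_2.$$
For large $j$, the map $(g'_j)^{-1}g_j$ is an admissible open embedding of $X_y\cap O$ in $X_y$, and it tends to the inclusion. By Thm.\ \ref{sieb} it agrees on $X_y\cap\overline{V_1}\cap\overline{V_2}$ with an admissible homeomorphism $\theta_j$ of $X_y$, supported in $O$, such that $\theta_j\to\mathrm{id}$ uniformly.

Set $G_j:=g_j$ on $X_y\cap V_1$ and $G_j:=g'_j\theta_j$ on $X_y\cap V_2$. The two definitions agree on the overlap. The maps $G_j$ tend uniformly to the inclusion, and each is an admissible open embedding on each of the two pieces. Let $L\subset W\Subset V_1\cup V_2$. Any two sufficiently close points of $W$ lie in a common $V_i$, so $G_j$ is injective on $X_y\cap W$ for large $j$. Finally, a compact subset of $W$ is the union of a compact subset of $V_1\cap W$ and a compact subset of $V_2\cap W$. The condition on the images of the $G_j$ therefore follows from the same condition for $g_j$ and $g'_j$.
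\end{proof}

\section{A criterion for equisingularity}

\begin{theorem}\label{criterion}
Let $\Sigma_0(h)$ be the set of points $(z,y)\in X$ such that some sequence $y_j\to y$ is not regular at $z$. Then $\Sigma(h)$ is the closure of $\Sigma_0(h)$.
\end{theorem}
\begin{proof}
If $\phi$ is a trivialization at $(z,y)$, then the maps $\phi_{y_j}$ are comparison maps near $z$. Hence $\Sigma_0(h)\subset\Sigma(h)$. For the converse, we shrink $\Omega$ and $Y$ so that $\Sigma_0(h)$ is empty and $Y$ is embedded in an affine space, and we prove equisingularity at a point $(z_0,y_0)\in X$. By Lem.\ \ref{glue}, every convergent sequence in $Y$ is regular on every $W\Subset\Omega$.

Triangulate $X_{y_0}$ with $z_0$ as a vertex, and let $U$ be the open star of $z_0$. It is an open cone in which the marked subsets are subcones. Exhaust it by concentric closed cones $U_k$, with interiors $\mathring U_k$ and frontiers $\partial U_k$, so that $U_k\subset\mathring U_{k+1}$. Let $s_k\colon U\to\mathring U_{k+1}$ be a radial homeomorphism that fixes $U_k$ pointwise. It is joined to the identity of $U$ by a path of admissible open embeddings that fix $U_k$ pointwise. Set
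$$\E:=\{(y,e)\ :\ e\colon U\to X_y\ \text{is an admissible open embedding}\}\subset Y\times C(U,\Omega),$$
and denote by $\pi\colon\E\to Y$ the projection. We will find a local section of $\pi$.

\textbf{A covering property.} Suppose $(y_j,e_j)\in\E$ converges to $(y,e)\in Y\times C(U,\Omega)$, with $e$ injective. Let $w\in\mathring U_k$, and let $O$ be the connected component of $e(w)$ in $X_y\setminus e(\partial U_k)$. It is open in $X_y$. We claim that
\begin{equation}\label{cover}
z_j\in X_{y_j}\ \text{ and }\ z_j\to z\in O\quad\Longrightarrow\quad z_j\in e_j(U_k)\ \text{ for large } j.
\end{equation}
Choose a compact connected set $C\subset O$ that is a neighborhood in $X_y$ of both $z$ and $e(w)$. Let $g_j$ be comparison maps near $C$. For large $j$ the connected set $g_j(C)$ contains $z_j$ and $e_j(w)$, and it misses $e_j(\partial U_k)$. The set $e_j(\mathring U_k)$ is open and closed in $X_{y_j}\setminus e_j(\partial U_k)$. So it contains $g_j(C)$, which proves (\ref{cover}).

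\textbf{Completeness.} Let $\mathcal G$ be the set of pairs $(y,e)$ such that $e$ is injective, $e(U)\subset X_y$, and $e^{-1}(X^i_y)=U\cap X^i_{y_0}$ for all $i$. It is cut out by the closed conditions $e(U)\subset X_y$ and $e(U\cap X^i_{y_0})\subset X^i_y$, together with countably many open conditions of the form $e(C)\cap e(C')=\emptyset$ or $e(C)\cap X^i_y=\emptyset$, with $C$ and $C'$ compact. Thus $\mathcal G$ is a $G_\delta$ subset of a completely metrizable space.

Suppose $(y,e)\in\mathcal G$ is a limit of points $(y_j,e_j)\in\E$. By regularity, each $z\in O$ is a limit of points $z_j\in X_{y_j}$. So (\ref{cover}) gives $O\subset e(U_k)$. Since $e|_{U_k}$ is an embedding, $e$ is open at $w$. As $w$ and $k$ are arbitrary, $(y,e)\in\E$. Therefore $\E$ is closed in $\mathcal G$, and it is completely metrizable.

\textbf{The projection $\pi$ is open.} Let $(y,e)\in\E$ and $y_j\to y$. Fix $k$, and take comparison maps $g_j$ on an open set $W$ with $e(U_{k+2})\subset X_y\cap W\subset e(U)$. For large $j$ we have $(y_j,g_jes_k)\in\E$, and $g_jes_k\to e$ uniformly on $U_k$. Since $k$ is arbitrary, every neighborhood of $(y,e)$ meets $\pi^{-1}(y_j)$ for large $j$.

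\textbf{Local connectivity of the fibers.} We claim that for each $m\ge0$ and each neighborhood $\mathcal V$ of $(y,e)$ in $\E$, there is a smaller neighborhood $\mathcal V'$ such that, for all $y'$, every continuous map $S^m\to\mathcal V'\cap\pi^{-1}(y')$ is null-homotopic in $\mathcal V\cap\pi^{-1}(y')$.

We may assume that $\mathcal V$ consists of the pairs $(y',f)$ with $y'$ near $y$ and $|f-e|<\epsilon$ on $U_k$. It suffices to take maps $\sigma_j\colon S^m\to\pi^{-1}(y_j)$ that tend uniformly to $(y,e)$, and to contract $\sigma_j$ in $\mathcal V\cap\pi^{-1}(y_j)$ for large $j$. Let $g_j$ be as in the preceding step. For large $j$ and every embedding $f$ in the image of $\sigma_j$, the map
$$\tilde f:=e^{-1}g_j^{-1}f\colon\mathring U_{k+2}\to U$$
is a well-defined admissible open embedding. It depends continuously on $f$, and it tends to the inclusion as $j\to\infty$, uniformly in $f$. Apply Thm.\ \ref{sieb} with $C=U_{k+1}$. The path
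$$t\mapsto g_j\,e\,\theta^{\tilde f}_t\,s_k$$
lies in $\pi^{-1}(y_j)$ and joins $g_jes_k$ to $fs_k$. For large $j$ it stays within $\epsilon$ of $e$ on $U_k$. The radial path from $fs_k$ to $f$ is constant on $U_k$. Both paths depend continuously on $f$, and $g_jes_k$ does not depend on $f$. This proves the claim.

\textbf{Selection.} We have shown that $y\mapsto\pi^{-1}(y)$ is a lower semicontinuous map from the open subset $\pi(\E)$ of $Y$ to a family of nonempty closed subsets of a complete metric space, and that this family is equi-$LC^m$ for all $m$. Michael's theorem \cite[Thm.\ 1.2]{Mic56} states that for such a map on a finite-dimensional paracompact space, a selection over a closed subset extends continuously to a neighborhood. We obtain a continuous section $y\mapsto(y,e_y)$ of $\pi$ over an open neighborhood $N$ of $y_0$, with $e_{y_0}$ the inclusion.

Set $\phi(w,y):=(e_y(w),y)$. This map is continuous and injective, so it is an embedding on compact sets. By (\ref{cover}), if $w\in\mathring U_k$ and $N'$ is a compact neighborhood of $y$ in $N$, then $\phi(U_k\times N')$ is a neighborhood of $\phi(w,y)$ in $X$. Therefore $\phi$ is an open embedding.
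\end{proof}

\section{Proof of Theorem \ref{disk}}

Trivializations pull back, so (i) implies (ii). Assume (ii). Fix $(z,y)\in X$, a closed cube $Q\subset\Omega$ centered at $z$, and an open ball $W$ about $z$ whose closure lies in the interior of $Q$. By Thm.\ \ref{criterion} it suffices to show that $d_W(y')\to0$ as $y'\to y$.

Let $\epsilon>0$ be so small that $Q$ contains the $3\epsilon$-neighborhood of $W$. Subdivide $Q$ into closed cubes of diameter less than $\epsilon$. Let $N$ be a compact semianalytic neighborhood of $y$ in $Y$. By Hardt's triviality theorem for bounded subanalytic sets (see \cite[Chp.\ 9]{vdD98}), $N$ is a finite union of subanalytic sets $S$ over each of which $X\cap(Q\times N)\to N$ is trivial, compatibly with the marked subsets and with the small cubes. So for any $y',y''\in S$ there is an admissible homeomorphism $X_{y'}\cap Q\to X_{y''}\cap Q$ that preserves each small cube. It moves each point by less than $\epsilon$.

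Suppose $y\in\overline S$. The curve selection lemma for subanalytic sets gives a real analytic arc $\gamma$ with $\gamma(0)=y$ and $\gamma(t)\in S$ for small $t>0$. The complexification of $\gamma$ maps a small disk into $Y$, because the local equations of $Y$ vanish on $\gamma(t)$ for small $t>0$. By (ii) and Thm.\ \ref{criterion}, applied to the pullback, the sequence $\gamma(1/j)\to y$ is regular at every point of $\Omega$. By Lem.\ \ref{glue} it is regular on $W$. So $S$ contains a point $y'$ with $d_W(y')<\epsilon$. Lem.\ \ref{compare} now gives $d_W\le2\epsilon$ on all of $S$.

The sets $S$ with $y\in\overline S$ cover a neighborhood of $y$. As $\epsilon$ is arbitrary, the theorem follows. \hfill\qedsymbol

\begin{example}\label{generic}
Let $Y=\C^2$ with coordinates $(a,b)$, and let $X_{(a,b)}\subset\C^3$ be the image of $s\mapsto(s^2,\,s^3-as,\,bs)$. This map is injective unless $b=0$ and $a\neq0$, in which case the fiber has a node. So the family is trivial along every germ of a disk through $0$ that is not contained in $\{b=0\}$. Yet it is not equisingular at $0$, because $X_0$ is a topological manifold.
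\end{example}

\textbf{Remark.} For a germ $(X,0)$, Thm.\ \ref{disk} is to be applied to a small representative, with disks centered at all of the points of its base. We do not claim that it is enough to test at the single point $0$.

\section{Zariski openness}

\subsection{Change of base}
Call finitely many holomorphic maps $\pi_\alpha\colon Y_\alpha\to Y$ a {\it complete family at} $y_0$ if there are compact sets $K_\alpha\subset Y_\alpha$ whose images cover a neighborhood of $y_0$. Denote by $h_\alpha$ the pullback of $h$ to $Y_\alpha$.

\begin{lm}\label{descent}
Let $(\pi_\alpha)$ be a complete family at $y_0$, and let $z_0\in X_{y_0}$. Suppose that $\Sigma(h_\alpha)$ is analytic near $(z_0,y')$ for all $\alpha$ and all $y'\in\pi_\alpha^{-1}(y_0)$. Then $\Sigma(h)$ is analytic near $(z_0,y_0)$.
\end{lm}
\begin{proof}
Shrink $\Omega$, replace $Y_\alpha$ by a neighborhood of $K_\alpha\cap\pi_\alpha^{-1}(y_0)$, and intersect $K_\alpha$ with the preimage of a small compact neighborhood of $y_0$. We may then assume that each $\Sigma(h_\alpha)$ is analytic. Let $N$ be an open neighborhood of $y_0$ covered by the $\pi_\alpha(K_\alpha)$, and set $p_\alpha:=\mathrm{id}\times\pi_\alpha$. We claim that, over $N$,
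\begin{equation}\label{images}
\Sigma(h)=\bigcup_\alpha p_\alpha\bigl(\Sigma(h_\alpha)\bigr)=\bigcup_\alpha p_\alpha\bigl(\Sigma(h_\alpha)\cap(\Omega\times K_\alpha)\bigr).
\end{equation}
The first set contains the second because trivializations pull back. The second contains the third, which is closed.

Let $(z,y)$, with $y\in N$, lie outside the third set. Choose a ball $W\Subset\Omega$ about $z$ such that $\overline W\times\{y\}$ misses that set, and let $y_j\to y$. Every subsequence has a further subsequence that lifts to a convergent sequence in some $K_\alpha$, with limit $y'$ say. The family $h_\alpha$ is equisingular at all of its points in $\overline W\times\{y'\}$. So the lifted sequence is regular on $W$, by Thm.\ \ref{criterion} and Lem.\ \ref{glue}. It follows that $d_W(y_j)\to0$. Thus $\Sigma_0(h)$ lies in the third set, and Thm.\ \ref{criterion} gives (\ref{images}).

By (\ref{images}) the holomorphic map $\bigsqcup_\alpha\Sigma(h_\alpha)\to\Omega\times Y$ is semiproper over $\Omega\times N$: the part of its image in any compact set is the image of a compact set. By Kuhlmann's theorem (\cite{Kuh64}, see also \cite[Chp.\ 5]{Whi72}), the image of a semiproper holomorphic map is analytic.
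\end{proof}

\subsection{Relative conormal spaces}
Suppose $Y$ is smooth, and let $S\subset\Omega\times Y$ be a complex submanifold on which $h$ is a submersion. The {\it relative conormal bundle} of $S$ is the set of triples $(z,\xi,y)\in\Omega\times(\C^n)^*\times Y$ such that $z\in S_y$ and $\xi$ vanishes on $T_zS_y$. Its dimension is $n+\dim Y$.

\begin{definition}
The family is {\it prepared} if $Y$ is a ball and there is a proper analytic subset $D\subset Y$, with complement $Y^\circ$, such that the following hold.
\begin{enumerate}
\item[(a)] The set $h^{-1}(Y^\circ)$ has a Whitney stratification, compatible with the marked subsets, such that $h$ is a submersion on each stratum.
\item[(b)] The relative conormal bundles of the strata lie in a closed analytic subset $\Lambda$ of $\Omega\times(\C^n)^*\times Y$ that is conic in $\xi$ and satisfies $\dim\Lambda_y\le n$ for all $y\in Y$.
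\end{enumerate}
\end{definition}

We use the local flattening theorem of Hironaka, Lejeune-Jalabert and Teissier \cite{HLT73}. Let $V\to Y$ be holomorphic, and let $L$ be a compact subset of its fiber over $y_0$. The theorem provides a complete family at $y_0$, in which each $\pi_\alpha$ is a finite composition of local blowups with nowhere dense centers, such that the strict transform of $V$ is flat over $Y_\alpha$ at all of its points above $L$. The next lemma is a weak form of the construction in \cite{Sab83}.

\begin{lm}\label{prepare}
Suppose $Y$ is smooth and $(z_0,y_0)\in X$. Then there is a complete family at $y_0$, with $\dim Y_\alpha=\dim Y$, such that $h_\alpha$ is prepared near $(z_0,y')$ for each $y'\in\pi_\alpha^{-1}(y_0)$.
\end{lm}
\begin{proof}
Near $(z_0,y_0)$ choose a finite complex Whitney stratification of $X$, compatible with the marked subsets, such that $h$ has constant rank on each stratum. Let $Z$ be the union of the closures of the strata on which this rank is less than $\dim Y$. Then $h(Z)$ has measure zero. Let $C\subset X\times\check{\mathbb P}^{n-1}$ be the union of the closures of the projectivized relative conormal bundles of the other strata. It is analytic, of pure dimension $n-1+\dim Y$. Apply local flattening to $V:=Z\sqcup C$, taking for $L$ the preimage of $(z_0,y_0)$.

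Fix $y'\in\pi_\alpha^{-1}(y_0)$. Because $V$ is proper over $X$, its strict transform is flat above a whole neighborhood of $(z_0,y')$. Flat maps are open, so the strict transform of $Z$ is empty there. The nonempty fibers of the strict transform of $C$ have dimension $n-1$. Outside a nowhere dense analytic subset of $Y_\alpha$, the map $\pi_\alpha$ is a local isomorphism and strict transforms coincide with pullbacks. So the pulled-back stratification satisfies (a). For $\Lambda$ take the union of the zero section and the cone over the strict transform of $C$; then (b) holds.

Finally, replace $Y_\alpha$ by a resolution of singularities and enlarge $D$ by the exceptional set. Pulling back $\Lambda$ does not change its fibers, and the family remains complete because a resolution is proper and surjective.
\end{proof}

\begin{proposition}\label{independent}
Suppose the family is prepared, and let $(z,y)\in X$. If one sequence in $Y^\circ$ that tends to $y$ is regular at $z$, then all such sequences are.
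\end{proposition}
\begin{proof}
Suppose the given sequence is regular on a small ball $W$ about $z$, and let $\epsilon>0$ be small. Choose a real parallelepiped $Q\subset\Omega$ whose interior contains the closed $3\epsilon$-neighborhood of $W$. Subdivide it by a grid into cells of diameter less than $\epsilon$.

Identify complex covectors with their real parts. The real affine group of $\C^n$ acts transitively on the manifold of rays of nonzero covectors, which has dimension $4n-1$. The rays in $\Lambda_y$ form a countable union of submanifolds of dimension at most $2n-1$. The rays conormal to a proper real affine subspace form a submanifold of dimension $2n-1$. By Sard's theorem a general translate of the second set misses the first. So, after a small affine perturbation of the grid, no nonzero covector of $\Lambda_y$ is conormal to the affine span of a cell. Because $\Lambda$ is closed and $Q$ is compact, the same is true over $Q$ for $\Lambda_{y'}$, for all $y'$ in a ball $N$ about $y$.

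Hence, for $y'\in N\cap Y^\circ$, the strata of $X_{y'}$ are transverse to all cells. Intersecting the strata with the relatively open cells gives a Whitney stratification of $X\cap(Q\times(N\cap Y^\circ))$. The projection to $N\cap Y^\circ$ is proper, and it is a submersion on each stratum. The manifold $N\cap Y^\circ$ is connected. So by Thom's first isotopy lemma \cite{Mat12}, any two of the sets $X_{y'}\cap Q$ with $y'\in N\cap Y^\circ$ are related by an admissible homeomorphism that preserves the cells. Some $y'\in N\cap Y^\circ$ satisfies $d_W(y')<\epsilon$. By Lem.\ \ref{compare} we get $d_W\le2\epsilon$ on $N\cap Y^\circ$, and $\epsilon$ is arbitrary.
\end{proof}

We also need the generic topological triviality of families of function germs. Let $P$ be a complex space, and consider finitely many closed analytic subsets $Z^i$ of a neighborhood of $\{0\}\times\{0\}\times P$ in $\C^n\times\C\times P$. Denote by $\tau$ the coordinate on the factor $\C$. Then $P$ has locally a finite complex analytic stratification with the following property: for $p,p'$ in the same stratum, some homeomorphism germ of $(\C^n\times\C,0)$ preserves $\tau$ and carries each $Z^i_p$ onto $Z^i_{p'}$. This is a standard consequence of the existence of Thom stratifications for a single function \cite{Hir77} and of the second isotopy lemma \cite{Mat12}; see also \cite{Par20}.

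\vspace{.2cm}
\begin{center}\textbf{Proof of Theorem \ref{open}}\end{center}
\vspace{.2cm}

We use induction on $\dim Y$. If $\dim Y=0$, then $\Sigma(h)$ is empty. In general, apply Lem.\ \ref{descent} first to a resolution of $Y$ and then to the complete family of Lem.\ \ref{prepare}. This reduces the problem to the case of a prepared family.

Denote by $h_D$ the restriction of the family over $D$. Let $\Sigma^\circ$ be the set of points $(z,y)\in X$ such that the sequences in $Y^\circ$ tending to $y$ are not regular at $z$. By Prop.\ \ref{independent} this condition does not depend on the sequence. Every sequence in $Y$ splits into a part in $D$ and a part in $Y^\circ$. Hence $\Sigma_0(h)=\Sigma_0(h_D)\cup\Sigma^\circ$, and Thm.\ \ref{criterion} gives
$$\Sigma(h)=\Sigma(h_D)\cup\overline{\Sigma^\circ}.$$
The set $\Sigma(h_D)$ is analytic by induction.

After shrinking $Y$, there is a vector $v$ such that every line parallel to $v$ meets $D$ in a discrete set. So for every $y$ we have $y+v/j\in Y^\circ$ for large $j$. Thus $(z,y)\in\Sigma^\circ$ if and only if the sequence $y+v/j$ is not regular at $z$. Set $X^0:=X$, $P:=X$, and
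$$Z^i:=\{(w,\tau,(z,y))\ :\ (z+w,\,y+\tau v)\in X^i\},\qquad i=0,\dots,s.$$
The condition $p\in\Sigma^\circ$ says that the sequence $\tau=1/j$ is not regular at $0$ for the one-parameter family $Z^0_p$, with the $Z^i_p$ marked. This condition is invariant under homeomorphism germs that preserve $\tau$, since we can conjugate comparison maps by such a germ. By generic triviality, $\Sigma^\circ$ is locally a union of strata of a complex analytic stratification of $X$. So its closure is analytic.

In the algebraic case, extend $h$ locally to a morphism $\bar h$ of projective varieties, and mark the closures of the $X^i$. By Chow's theorem $\Sigma(\bar h)$ is algebraic, and $\Sigma(h)$ is its intersection with $X$. \hfill\qedsymbol

\section{Ambient equisingularity}

\subsection{Proof of Theorem \ref{ambient} (i)}
An embedding of a compact set in $\R^m$ is {\it $1$-LCC} if small loops in the complement of its image bound small disks in that complement. We use the following form of the taming and local unknotting theorems in codimension three (\cite{BS70}, see \cite[Chp.\ 5]{DV09}).

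\begin{theorem}[Bryant--Seebeck]\label{unknot}
Let $m\ge5$, let $K$ be a compact polyhedron of dimension at most $m-3$, and let $f\colon K\to\R^m$ be a $1$-LCC embedding. For each $\epsilon>0$ there is a $\delta>0$ such that every $1$-LCC embedding of $K$ within $\delta$ of $f$ has the form $G\circ f$, where $G$ is a homeomorphism of $\R^m$ that moves each point by less than $\epsilon$.
\end{theorem}

Shrink the family so that it is equisingular everywhere and all fibers have dimension at most $n-2$. By Thm.\ \ref{criterion} we have to show that each sequence $y_j\to y$ is regular at each $z\in\Omega$ for the family $\Omega\times Y$, with $X$ and the $X^i$ marked. This is clear if $z\notin X_y$. Otherwise, choose a small open ball $W$ about $z$ and comparison maps $g_j$ for $X$ on a neighborhood of $\overline W$. Set $K:=X_y\cap\overline W$. It is homeomorphic to a compact polyhedron of dimension at most $2n-4$.

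The sets $K$ and $g_j(K)$ lie in analytic subsets of $\Omega$ of real codimension at least four. A loop that misses $K$ or $g_j(K)$ can be pushed off the corresponding analytic set, and a disk in general position that spans it then misses the analytic set too. So the inclusion of $K$ and the maps $g_j|_K$ are $1$-LCC. If $n\ge3$, Thm.\ \ref{unknot} extends the maps $g_j|_K$ to homeomorphisms $G_j$ of $\C^n$ that tend uniformly to the identity. If $n=2$, we may assume that $K$ is a point and take translations for the $G_j$.

Let $W'\Subset W$ be a smaller ball about $z$. Suppose $w\in W'$ and $G_j(w)\in X_{y_j}$. For large $j$ the set $G_j(W')$ lies in a fixed compact subset of $W$. So $G_j(w)=g_j(w')=G_j(w')$ for some $w'\in K$, and hence $w\in K$. Since the $g_j$ are admissible, the maps $G_j|_{W'}$ are admissible for the ambient family. They are the required comparison maps. \hfill\qedsymbol

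\subsection{Proof of Theorem \ref{ambient} (ii)}
Shrink the family so that it is equisingular everywhere and all fibers have pure dimension $n-1$. The points at which a fiber has embedding dimension $n$ form an analytic set that meets $X_0$ in at most one point. So we may also assume that each fiber is smooth away from a finite set.

By Thm.\ \ref{disk} it suffices to prove that the pullback $X'$ to a disk, with coordinate $t$, is ambiently equisingular at each point $z$ of $X'_0$. Near $z$ the set $X'$ is a topological product, so it has pure dimension $n$. Let $F$ be a reduced equation for it. The subspace $\{F_t=0\}$ is contained in $X'_t$ and has the same support. Hence $F_0$ has at most an isolated critical point at $z$, and we may assume that $z$ is critical.

Let $B$ be a Milnor ball at $z$, and let $\phi$ be a trivialization of $X'$ at $z$. There are a contractible neighborhood $U$ of $z$ in $X'_0$ and a smaller Milnor ball $B'$ such that
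$$X'_t\cap B'\subset\phi_t(U)\subset X'_t\cap B$$
for small $t$. The composite inclusion is a homotopy equivalence for small $t$, so $X'_t\cap B$ is contractible. Comparing this set with a smooth fiber of $F_t$ gives
$$1=\chi(X'_t\cap B)=1+(-1)^{n-1}\Bigl(\mu(F_0,z)-\sum_{w\in X'_t\cap B}\mu(F_t,w)\Bigr).$$
So all critical points of $F_t$ in $B$ lie on its zero fiber. By the nonsplitting theorem of Gabrielov, Lazzeri and L\^e (see \cite{Le73}), there is only one. The critical locus thus maps bijectively onto a disk, and so it is the image of a holomorphic section. Along this section $F_t$ has constant Milnor number.

A holomorphic one-parameter family of function germs with isolated critical points and constant Milnor number is topologically right-trivial. This is proved in \cite{Tim77} for $n\ne3$, building on \cite{LR76}, and in \cite{OAI26} for $n=3$. In particular, $X'$ is ambiently equisingular at $z$. \hfill\qedsymbol

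\subsection{The family (\ref{example})}
We prove the last assertion of Thm.\ \ref{ambient}. Families of quadratic forms with variable coefficients were used to produce counterexamples in equisingularity by Fern\'andez de Bobadilla \cite{Bob05}. The term $g:=u^3+v^5$ serves to make the fibers topological manifolds, as in Brieskorn's examples.

\textbf{Local types.} The singular locus of $X_t$ is $\{p=q=u=v=0\}$. Near a singular point with $4ab\ne t^2$, a change of coordinates that preserves $t$ brings (\ref{example}) to the form $p^2+q^2+g$. If $4ab=t^2$ and $(a,b)\neq(0,0)$, completing the square brings it to the form $p^2+bq^2+g$. The only remaining singular point is the origin of $X_0$, with equation $ap^2+bq^2+g$. In particular, the family is analytically trivial near every point other than $0$.

The Milnor fiber of $p^2$ is $S^0$, with monodromy $-1$. That of $bq^2$ is homotopy equivalent to $S^1$, with monodromy $1$. That of $g$ is a bouquet of eight circles, and its monodromy $T$ has the cyclotomic polynomial $\Phi_{15}$ as its characteristic polynomial. By the join theorem \cite{Sak74}, the Milnor fibers of the three local types are bouquets of eight spheres of dimensions $3$, $4$ and $5$, with monodromies $T$, $-T$ and $T$.

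The higher homotopy groups of the local complement of a hypersurface are those of its Milnor fiber. So for $t\neq0$, no germ of the pair $(\C^6,X_t)$ is homeomorphic to the germ of $(\C^6,X_0)$ at $0$. Hence the family is not ambiently equisingular at $0$.

\textbf{The fibers are contractible manifolds.} We have $\Phi_{15}(1)=\Phi_{15}(-1)=1$. By the Wang sequence and Alexander duality, the link of every point of $X_t$ has the integral homology of $S^9$. The links are simply connected by \cite[Thm.\ 5.2]{Mil68}. A polyhedral homology manifold of dimension at least five with simply connected vertex links is a topological manifold (Cannon and Edwards, see \cite{Can79}). So every $X_t$ is a topological $10$-manifold.

Let $\Gamma\subset X_0\times X_t$ be the set of pairs of points that have the same coordinates $p,q,u,v$ and are at distance at most $|t|$. The two projections of $\Gamma$ are proper semialgebraic maps. Up to translation and sign, each of their fibers has the form
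$$\{(\alpha,\beta)\in\C^2\ :\ \alpha p^2+\beta q^2=tpq,\ \ |\alpha|^2+|\beta|^2\le|t|^2\}.$$
This set is convex, and it is nonempty because $|pq|^2\le|p|^4+|q|^4$. By \cite{Sma57} both projections are homotopy equivalences. The fiber $X_0$ is weighted homogeneous, hence contractible. So $X_t$ is contractible.

\textbf{Equisingularity.} Give $v$ weight $3$, and give $a,b,p,q,u,t$ weight $5$. Then (\ref{example}) is weighted homogeneous, and so is
$$\rho:=(|a|^2+|b|^2+|p|^2+|q|^2+|u|^2)^3+|v|^{10}.$$
The local types define a Whitney stratification of $X\setminus\{0\}$ on whose strata $t$ is a submersion. By homogeneity, the levels of $\rho$ are transverse to the strata of $X_0\setminus\{0\}$. Fix a small $r>0$. For small $t$, the level $\rho=r$ is transverse to the strata of $X_t$. By scaling, so are all the higher levels. Hence $K_t:=X_t\cap\{\rho\le r\}$ is a deformation retract of $X_t$, and so it is a contractible compact polyhedron.

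By the first isotopy lemma, there are homeomorphisms from $X_t\cap\{r\le\rho\le1\}$ to $X_0\cap\{r\le\rho\le1\}$ that preserve the two boundary levels and whose displacement tends to $0$ with $t$. Set $W:=\{\rho<1\}$. Compose these homeomorphisms with a map along the real orbits in $X_0$ that collapses the level $\rho=r$ to $0$, is a homeomorphism elsewhere, and is the identity for $\rho\ge2r$. Send $K_t$ to $0$. The result is a proper surjection $X_t\cap W\to X_0\cap W$ whose only nontrivial fiber is $K_t$.

A proper cell-like map between manifolds of the same dimension, at least five, is a uniform limit of homeomorphisms \cite{Sie72b}. We therefore obtain homeomorphisms $X_0\cap W\to X_t\cap W$ whose displacement is as small as we like, provided that first $r$ and then $t$ is small. So $d_W(t)\to0$ as $t\to0$. Hence $\Sigma_0(h)$ is empty, and Thm.\ \ref{criterion} shows that the family is equisingular everywhere. \hfill\qedsymbol

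\textbf{Remark.} By Thm.\ \ref{ambient} (i), the same family becomes ambiently equisingular when $\C^6$ is embedded as a hyperplane in $\C^7$.

\subsection{Equisingularity of curves}\mbox{}

\vspace{.2cm}
\begin{center}\textbf{Proof of Corollary \ref{curves}}\end{center}
\vspace{.2cm}

Part (i) is Thm.\ \ref{ambient} (i) for $n\ge3$ and Thm.\ \ref{ambient} (ii) for $n=2$. For $n=1$ there is nothing to prove.

Consider (ii). Choose representatives so that $Y$ is connected and the singular locus of the fibers is finite over $Y$. Suppose $\mu_y$ is constant and each fiber has at most one point with several branches. Pull the family back to a disk, and consider its germs at the singular points of the central fiber. By \cite[Thm.\ 4.2.2]{BG80}, each of these germs has connected nearby fibers, and its total Milnor number cannot increase away from the center. The sum of these numbers is constant, so each of them is constant. Distinct irreducible components of a fiber can meet only at the point with several branches. By connectedness, either the fiber is irreducible or all of its components pass through that point. So each germ is equisingular, by \cite[Thm.\ 1.3]{BGR} applied over a disk. By Thm.\ \ref{disk} the original family is equisingular, and by (i) it is ambiently equisingular.

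Conversely, suppose the family is equisingular at $0$. For $y$ near $0$, all singular points of $X_y$ lie in the image of a trivialization at $0$. The points with several branches are those at which a curve is not a topological manifold, so $X_y$ has at most one of them. By the converse part of \cite[Thm.\ 1.3]{BGR}, the function $\mu_y$ is constant along every holomorphic disk near $0$. Any two points of a connected complex space are joined by a chain of disks. Hence $\mu_y$ is constant. \hfill\qedsymbol

\end{document}
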